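\documentclass[a4paper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\MM}{\mathrm{MM}}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\wt}[1]{\langle #1\rangle}
\newcommand{\Test}{\textsc{Test}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}

\title{Approximating Maximum Matching Size from Random Edges\\ in Small Space: The Threshold Is Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How accurately can the size of a maximum matching be estimated in polylogarithmic space when the edges of the graph arrive in random order, or as iid samples? Kapralov, Mitrovi\'c, Norouzi-Fard and Tardos obtained a constant factor from iid samples, and Farhadi, Hajiaghayi and Monemizadeh recently obtained the factor $2^{28}$ in random order. We show that the threshold is $2$ in both models. For every $\eps>0$, a $(2+\eps)$-approximation can be computed with $O_\eps(\log^2 n)$ bits, in one pass over a random order stream or from $O_\eps(m)$ iid samples. A $(2-\eps)$-approximation requires $n^{\Omega_\eps(1)}$ bits in either model, even on bipartite graphs.

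The algorithm simulates a greedy process, and its analysis rests on the exchangeability of the stream. The lower bound hides a large matching among much denser decoy edges. Its main tool is a lemma showing that a small memory can keep track of only a few edges that it has not yet verified.
\end{abstract}

\tableofcontents

\section{Introduction}

A streaming algorithm sees a graph with $n$ vertices and $m$ edges one edge at a time. If its memory is much smaller than $n$, it cannot store a large matching, but it may still be able to estimate the size of one. Kapralov, Khanna and Sudan~\cite{KKS14} showed that this is possible, up to a polylogarithmic factor and in polylogarithmic space, when the edges arrive in random order. Kapralov, Mitrovi\'c, Norouzi-Fard and Tardos~\cite{KMNT20} obtained a constant factor with $O(\log^2n)$ bits from $m$ iid edge samples, and a factor $O(\log^2 n)$ in random order. Farhadi, Hajiaghayi and Monemizadeh~\cite{FHM26} then obtained a constant factor, namely $2^{28}$, in random order with the same space. As far as we know, no lower bound excluded a $(1+\eps)$-approximation in polylogarithmic space in either model. This leaves the following question.

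\begin{center}
\fbox{\parbox{0.88\textwidth}{\centering
What is the best approximation to maximum matching size that can be achieved\\ in small space from randomly arriving edges?}}
\end{center}

We determine the answer in both models. Our first result is the algorithm.

\begin{theorem}\label{thm:upper}
For every $\eps\in(0,1/2)$ there is an algorithm that makes one pass over a random order stream of the edges of a graph, uses $2^{\poly(1/\eps)}\log^2n$ bits of memory, and outputs a $(2+\eps)$-approximation to the maximum matching size with probability at least $4/5$. It does not need to know $m$. Given $m$, the same guarantee can be obtained from $O(m\log(1/\eps))$ iid edge samples.
\end{theorem}

Theorem~\ref{thm:upper} is proved in Sections~\ref{sec:alg}--\ref{sec:correct}. Our second result, proved in Section~\ref{sec:lower}, is that the ratio cannot be improved, even with polynomially more space.

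\begin{theorem}\label{thm:lower}
For every $\eps\in(0,1)$ there is $\delta>0$ such that the following holds for every constant $c$ and all large $n$. Suppose an algorithm outputs a $(2-\eps)$-approximation to the maximum matching size of every $n$-vertex bipartite graph with probability at least $2/3$, either in one pass over a random order stream or from at most $cm$ iid edge samples. Then it uses at least $n^\delta$ bits of memory. This holds even if it is given $m$.
\end{theorem}

Theorem~\ref{thm:lower} also applies to algorithms for worst-case order. We do not settle the ratio exactly $2$, the best dependence on $\eps$, or whether $\log^2 n$ bits are necessary. Our iid algorithm takes a constant factor more samples than that of~\cite{KMNT20}.

\paragraph{Our techniques: a greedy process on an exchangeable stream.}
As in~\cite{KKS14,KMNT20}, we use a recursive vertex test with logarithmically many levels. Ours imitates randomized greedy: a vertex fails as soon as it meets a neighbor that passes the previous level. Two tests that read disjoint parts of the stream can be swapped without changing their joint law. Hence $v$ fails because of $w$ about as often as $w$ fails because of $v$, and the failures form a fractional matching. The same swap bounds the number of edges read. No comparison between sampling with and without replacement is needed. The test can use only a small constant fraction of the stream, so it leaves a residual graph of constant average degree. There we run greedy in reverse order of arrival, where the fate of an edge depends only on later edges.

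\paragraph{Our techniques: hiding a matching from a small memory.}
Each vertex of the hard instance carries a hidden random walk, whose endpoint decides whether it belongs to a vertex cover. Dense \emph{decoy} edges respect this cover, while a few \emph{special} edges do not. To tell a special edge from a decoy one must learn the next steps of the walks, and these are exposed only by much sparser edges. An algorithm would therefore have to remember many edges while it waits, and we prove that it cannot (Lemma~\ref{lem:forget}). This shows that a given special edge is noticed with polynomially small probability. We then choose the numbers of special edges at the vertices so that one must notice many at the same vertex to learn whether they contain a large matching.

\subsection{Related Work}

Local simulation of randomized greedy is due to Nguyen and Onak~\cite{NO08}. Our Lemma~\ref{lem:cost} is an analogue of the average query bound of Yoshida, Yamamoto and Ito~\cite{YYI09}; see also~\cite{Beh21}. Hashing vertices into few buckets is a standard device~\cite{CCE16,AKL17}. Monemizadeh, Muthukrishnan, Peng and Sohler~\cite{MMPS17} simulate local algorithms in random order on bounded degree graphs.

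In worst-case order, beating the ratio $3/2$ requires $\Omega(\sqrt n)$ space~\cite{EHL15}. We know of no earlier polynomial bound for a larger ratio in insertion-only streams. In random order, Assadi and Sundaresan~\cite{AS23} showed that a $(1+\eps)$-approximation requires $2^{\Omega(1/\eps)}$ space.

Assadi, Jiang and Xiang~\cite{AJX26} proved that the ratio $2$ is optimal for \emph{finding} a matching in near-linear space and worst-case order. The combinatorial skeleton of our instance is taken from their work: gambler's ruin walks with random delays, reflected steps, and the pairing of walks by their maxima. Hiding special edges among denser ones appears in the query lower bound of Behnezhad, Roghani and Rubinstein~\cite{BRR23}. Matching moments is the standard method for support size lower bounds~\cite{RRSS09}, and the sample lower bound of~\cite{KMNT20} matches subgraph counts in the same spirit. Our amplification step resembles the streaming XOR lemma~\cite{AV21}. The proof of Lemma~\ref{lem:forget} combines the Fourier method of~\cite{GKK07,KKS15} with a decomposition into structured and spread parts, as in~\cite{GPW17,FMW25}. What is new there is that the structured part does not grow with time.

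\section{Preliminaries}

\paragraph{Graphs and streams.} Input graphs are simple and have vertex set $[n]$. We write $\MM(G)$ for the maximum matching size. A number $Z$ is an $\alpha$-approximation if $Z\le\MM(G)\le\alpha Z$. Random order streams and iid streams are both \emph{exchangeable}: their law is invariant under permuting positions.

\paragraph{Rough estimates.} We use the following two results only to choose the size of a hash table.

\begin{theorem}\label{thm:rough}
A constant factor approximation to $\MM(G)$ can be computed with $O(\log^2n)$ bits
(a) from $m$ iid samples, with probability at least $4/5$ \cite[Theorem 1]{KMNT20}, and
(b) in one pass over a random order stream, with probability at least $2/3$ \cite[Theorem 1.1]{FHM26}.
\end{theorem}

\paragraph{Fractional matchings.} A fractional matching is a vector $z\ge0$ on the edges with load $\sum_{e\ni v}z_e\le1$ at each vertex. Its size is $|z|=\sum_ez_e$. By Edmonds' theorem~\cite{Edm65}, if every set of $2i+1$ vertices also spans weight at most $i$, then $|z|\le\MM(G)$.

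\paragraph{Hypercontractivity.} For a real function $g$ on a Boolean cube, $0<\rho\le1$ and $r\ge2$, we have~\cite[Chapters 9--10]{OD14}
\begin{equation}\label{eq:hyper}
\sum_\chi\rho^{\deg\chi}\,\hat g(\chi)^2\le\|g\|_{1+\rho}^2,
\qquad
\|g\|_r^2\le\sum_\chi r^{\deg\chi}\,\hat g(\chi)^2 .
\end{equation}

\section{Our Algorithm and Technical Overview}\label{sec:alg}

We map the vertices to $N$ \emph{buckets}, where $N$ is a large multiple of $\MM(G)$. Let $\bar G$ be the resulting multigraph on the buckets. Its loops stay in the stream but trigger no action. It now suffices to achieve a small additive error.

\begin{lemma}\label{lem:additive}
Let $1/\xi$ be a large integer, let $m,N\ge\xi^{-20}$ be given, and suppose the map to buckets is stored in $O(\log n)$ bits. In one pass over a random order stream, with $2^{\poly(1/\xi)}\log^2n$ bits, one can compute $Z$ such that with probability at least $0.95$
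\[
\tfrac12\MM(\bar G)-O(\xi N)\le Z\le\MM(G)+O(\xi N).
\]
From $\lceil2m\ln(1/\xi)\rceil$ iid samples the same holds with errors $O(\xi\log(1/\xi)N)$.
\end{lemma}

\subsection{The Vertex Test}

Let $\Delta_1=2/\xi$ and $\Delta_{j+1}=\lfloor(1+\xi)\Delta_j\rfloor\ge(1+\xi/2)\Delta_j$. Let $J$ be the largest integer with $T:=\sum_{j\le J}\Delta_j\le\xi^6m$. Then $J=O(\xi^{-1}\log n)$ and $\Delta_{J-1},\Delta_J=\Omega(\xi^7m)$.

\begin{algorithm}[h]
\caption{The vertex test. At level $0$ it passes without reading any edge.}\label{alg:test}
\begin{algorithmic}[1]
\Procedure{Test}{$v,j$}
\For{$l=1$ \textbf{to} $j$}
 \For{$i=1$ \textbf{to} $\Delta_l$}\Comment{step $i$ of level $l$}
  \State $e\gets$ next edge
  \If{$e$ joins $v$ to a bucket $w\ne v$ \textbf{and} $\Test(w,l-1)$ passes}
   \State \Return fail
  \EndIf
 \EndFor
\EndFor
\State \Return pass
\EndProcedure
\end{algorithmic}
\end{algorithm}

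A \emph{capped} test fails as soon as it asks for more than $T/\xi$ edges in total. A test has recursion depth at most $J$, so it needs $O(\xi^{-1}\log^2n)$ bits.

\subsection{Greedy on the Surviving Buckets}

We divide the positions of the stream as follows.
\begin{itemize}
\item The stream ends with $\xi^{-2}$ \emph{segments} of length $\lfloor\xi^3m\rfloor$ each.
\item Before the segments, the positions congruent to $a$ modulo $\xi^{-2}$ form \emph{lane} $a$, for $a=1,\dots,1/\xi$.
\item The remaining positions among the first $(1-2\xi)m$ are \emph{main} positions. They are split into $B=\xi^{-17}$ consecutive \emph{blocks}, each of size at most $m/B$.
\end{itemize}
To \emph{screen} a bucket $w$ at a main position, run the capped $\Test(w,J-1)$ in each lane, starting just after that position. These tests finish before the segments begin. A main position is \emph{accepted} if its edge is not a loop and each endpoint passes in at least two lanes. This is a property of the stream, whether or not the tests are actually run.

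The \emph{watcher} of bucket $v$ in block $b$ has $B$ cells, initially empty. When an edge $vw$ arrives at a position of the block and a cell is free, the watcher stores the edge and screens both endpoints. It frees the cell once $w$ has failed in all lanes but one. After the block it only finishes its screenings. Let $\mathcal L(v,b)$ be the set of accepted positions that it stored.

For segment $r$, let $A^r_{B+1}$ be the set of buckets $v$ that pass the capped $\Test(v,J)$ on that segment. For $b=B,\dots,1$ put
\[
A_b^r=\{v\in A^r_{b+1}:\text{no edge of }\mathcal L(v,b)\text{ joins $v$ to }A^r_{b+1}\},
\qquad Z_r=\tfrac12\bigl(N-|A_1^r|\bigr).
\]
Algorithm~\ref{alg:main} estimates the average of the $Z_r$.

\begin{algorithm}[h]
\caption{The estimator of Lemma~\ref{lem:additive}.}\label{alg:main}
\begin{algorithmic}[1]
\State Sample $\xi^{-2}$ buckets uniformly and independently, and let $V_1$ be the set sampled.
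\For{$b=1$ \textbf{to} $B$}
 \State Run the watchers of all $v\in V_b$ in block $b$.
 \State Let $V_{b+1}$ consist of $V_b$ and the endpoints of the edges in their cells when the block ends.
\EndFor
\State On each segment run the capped $\Test(v,J)$ for all $v\in V_{B+1}$ in parallel.
\State For each $r$, compute $A_b^r\cap V_b$ for $b=B+1,\dots,1$.
\State \Return $N/2$ times the fraction of pairs (sample $v$, segment $r$) with $v\notin A^r_1$.
\end{algorithmic}
\end{algorithm}

Since $|V_{B+1}|\le\xi^{-2}(B+1)^B$, the algorithm runs $2^{\poly(1/\xi)}$ tests at a time. This gives the space bound. Given the stream, its output is an unbiased estimate of the average of the $Z_r$, with standard deviation at most $\xi N$.

\section{Sample Complexity of the Vertex Test}\label{sec:cost}

In this section the stream is any exchangeable sequence of edges of length at least $T/\xi$.

For a string $t$ of edges, let $\wt t$ be the probability that the stream begins with $t$. This is zero if $t$ is too long. Otherwise it is also the probability of seeing $t$ at any prescribed distinct positions. For sets of strings, put $\wt{\cS_1\cdots\cS_r}=\sum_{t_i\in\cS_i}\wt{t_1\cdots t_r}$. By exchangeability, \emph{the factors can be reordered freely}. Moreover, the value does not increase if a factor is replaced by a prefix-free set of extensions of its strings, as one sees by moving that factor to the end.

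Let $P_v^j$ be the set of strings read by passing runs of the uncapped $\Test(v,j)$. Let $P_v^{j,i}$ be the set of strings read by runs that have just completed step $i$ of level $j$ without failing. Thus $P_v^{j,0}=P_v^{j-1}$ and $P_v^{j,\Delta_j}=P_v^j$. Let $U_v^j$ be the set of strings after which $\Test(v,j)$ asks for another edge. Sums over $e=vw$ range over the edges joining $v$ to another bucket.

A run that passes level $j-1$ can pass level $j$ or fail at one of its steps, and these outcomes are mutually exclusive. So for every set $\cS$,
\begin{equation}\label{eq:kill}
\wt{\cS P_v^j}+\sum_{i=1}^{\Delta_j}\sum_{e=vw}\wt{\cS\, P_v^{j,i-1}e\,P_w^{j-1}}\le\wt{\cS P_v^{j-1}} .
\end{equation}
Let $f_v^j$ be the double sum without the factor $\cS$. It is the probability that $v$ fails at level $j$ within the stream, and $\sum_{j\le J}f_v^j\le1-\wt{P_v^J}$.

\begin{lemma}\label{lem:cost}
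Let $\Phi_j=\sum_v\sum_{e=vw}\wt{P_v^j\,e\,U_w^j}$. Then $\Phi_j\le N$ for all $j\le J$, and $\sum_v\wt{U_v^J}\le2NT$.
\end{lemma}

\begin{proof}
An edge is requested either at an earlier level, or by a step of level $j$, or by a recursive call made in such a step. This gives the disjoint union
\begin{equation}\label{eq:U}
U_w^j=U_w^{j-1}\cup\bigcup_{i}P_w^{j,i-1}\cup\bigcup_i\bigcup_{f=wz}P_w^{j,i-1}f\,U_z^{j-1}.
\end{equation}
Substitute it into $\Phi_j$, and define
\[
\Psi=\sum_w\sum_i\sum_{e=wv}\sum_{f=wz}\wt{f\,U_z^{j-1}\,P_w^{j,i-1}e\,P_v^{j-1}} .
\]
The first part of~\eqref{eq:U} contributes at most $\Phi_{j-1}-\Psi$. This follows from~\eqref{eq:kill} with $\cS=eU_w^{j-1}$, after renaming the indices. In the other two parts, replace $P_v^j$ by $P_v^{j-1}$ and reorder the factors. The second part then contributes at most $\sum_wf_w^j$ and the third at most $\Psi$. Hence $\Phi_j\le\Phi_{j-1}+\sum_wf_w^j$. Since $\Phi_0=0$, we get $\Phi_j\le N$.

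Finally, \eqref{eq:U} gives $\sum_w\wt{U_w^j}\le\sum_w\wt{U_w^{j-1}}+\Delta_j(N+\Phi_{j-1})$. Sum this over $j$.
\end{proof}

\begin{lemma}\label{lem:frac}
Let $A$ be the set of buckets that pass the capped $\Test(v,J)$ run from the start of the stream. There is a vector $x\ge0$ on the non-loop edges such that
\[
\sum_{e\ni v}x_e\le\Prb[v\notin A],\qquad x_e\le T\wt e,\qquad \E\bigl[N-|A|\bigr]\le2|x|+O(\xi N).
\]
\end{lemma}

\begin{proof}
For $e=vw$ let $y_e^j=\wt{e\,P_v^jP_w^j}$, which is symmetric in $v$ and $w$. Let $x_e=\sum_{j=1}^J\Delta_jy_e^j\le T\wt e$. Since
\[
y_e^j\le\wt{P_v^{j,i-1}e\,P_w^{j-1}}\le y_e^{j-1},
\]
we have $\sum_{e\ni v}x_e\le\sum_jf_v^j\le1-\wt{P_v^J}\le\Prb[v\notin A]$. In particular $|x|\le N/2$. Using $\Delta_{j+1}\le(1+\xi)\Delta_j$ and $\sum_ey_e^0\le1$, we also have
\[
\sum_{v,j}f_v^j\le2\sum_{e,j}\Delta_jy_e^{j-1}\le2\Delta_1+2(1+\xi)|x| .
\]
A run stopped by the cap has more than $T/\xi$ prefixes in $U_v^J$. By Lemma~\ref{lem:cost}, the expected number of buckets whose run is stopped is at most $2\xi N$.
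\end{proof}

\section{Correctness of Algorithm~\ref{alg:main} (proof of Theorem~\ref{thm:upper})}\label{sec:correct}

\subsection{Crowded Positions}

Fix a segment $r$ and write $A=A^r_{B+1}$ and $A_b=A_b^r$. An accepted position is \emph{crowded} if both endpoints of its edge lie in $A$ and, for one endpoint $v$, either the watcher of $v$ has no free cell when the edge arrives, or another accepted position of the same block has an edge at $v$. Let $\cD_r$ be the set of crowded positions.

\begin{lemma}\label{lem:crowd}
$\E|\cD_r|=O(\xi N)$.
\end{lemma}

\begin{proof}
Suppose position $i$ holds $e=vu$ and is crowded at $v$. Let $a$ be a lane in which $u$ passes. For any stored or accepted edge $vw$, the test of $w$ has not failed in some lane $a'\ne a$. So one of two things happens.
\begin{itemize}
\item Another position of the block holds an edge $f=vw$ such that $w$ passes in a lane $a'\ne a$.
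\item There are $B$ earlier positions, each holding an edge $f=vw$ whose test of $w$ in a lane $a'\ne a$ is still running at time $i$.
\end{itemize}
In the second case, the edges of lane $a'$ between that position and $i$ form a string of $U_w^{J-1}$. Each length of this string occurs for at most $\xi^{-2}$ positions. In both cases the two edges and the tests of $v$, $u$ and $w$ occupy disjoint positions. Summing over $i$, $a$, $a'$ and the second position gives
\[
\E|\cD_r|\le m\xi^{-2}\sum_v\sum_{f=vw}\sum_{e=vu}\Bigl(\frac mB\wt{fP_w^{J-1}P_v^Je\,P_u^{J-1}}+\frac{\xi^{-2}}B\wt{fU_w^{J-1}P_v^Je\,P_u^{J-1}}\Bigr).
\]
By~\eqref{eq:kill}, $\Delta_j\sum_{e=vu}\wt{\cS P_v^je\,P_u^{j-1}}\le\wt{\cS P_v^{j-1}}$. Apply this with $j=J$ and then with $j=J-1$ to the first term. Apply it with $j=J$ to the second, and use Lemma~\ref{lem:cost}. We get
\[
\E|\cD_r|\le m\xi^{-2}\Bigl(\frac{mN}{B\Delta_J\Delta_{J-1}}+\frac{\xi^{-2}N}{B\Delta_J}\Bigr)=O(\xi^{-16}N/B)=O(\xi N).\qedhere
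\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:additive}}

Let $M_r$ consist of the accepted, uncrowded positions whose endpoints both lie in $A_{b+1}$, where $b$ is the block of the position. Both watchers store such a position, so neither endpoint lies in $A_b$. Two such positions in one block have disjoint edges. Hence $M_r$ is a matching of $\bar G$ inside $A$.

\paragraph{Upper bound on $Z_r$.}
Every bucket of $A\setminus A_1$ is removed through a position in $M_r\cup\cD_r$. Therefore
\[
Z_r\le Y_r+|\cD_r|,\qquad\text{where }Y_r=\tfrac12(N-|A|)+|M_r|\in[0,N].
\]
Condition on the stream before the segments and on the set of edges in each segment. The segments are then independent and each is in random order. Let $x$ be given by Lemma~\ref{lem:frac} for segment $r$, so that $x_e\le T/\lfloor\xi^3m\rfloor\le\xi^2$. Put $z_e=x_e+\Prb[e\in M_r]$. The load of $z$ at a bucket $v$ is at most $\Prb[v\notin A]+\Prb[v\in A]=1$. So $z$ is a fractional matching of $\bar G$, hence of $G$, and $|z|\le N/2$.

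Since $G$ is simple, a set of $2i+1\ge3$ vertices spans weight at most
\[
\min\{i+\xi^2i(2i+1),\ i+\tfrac12\}\le(1+2\xi)\,i .
\]
By Edmonds' theorem, $|z|\le\MM(G)+\xi N$. Lemma~\ref{lem:frac} now shows that the conditional mean of $Y_r$ is at most $|z|+O(\xi N)\le\MM(G)+O(\xi N)$. The $\xi^{-2}$ variables $Y_r$ are conditionally independent. By Chebyshev's inequality their average is at most $\MM(G)+O(\xi N)$ with probability $0.99$.

\paragraph{Lower bound on $Z_r$.}
Fix a maximum matching $M^*$ of $\bar G$. Call one of its edges \emph{lost} if both endpoints lie in $A$ but it occupies no accepted position. An accepted position with both endpoints in $A_1$ is crowded, since otherwise it would belong to $M_r$. Thus
\[
\MM(\bar G)\le2Z_r+|\cD_r|+\#\{\text{lost edges}\}.
\]
An edge misses the main positions with probability $O(\xi)$. Suppose it is at a given main position, and let $u$ be an endpoint. Consider the capped $\Test(u,J-1)$ in the $1/\xi$ lanes and on segment $r$. Their outcomes are exchangeable, and $u\in A$ implies that the last one passes. The probability that the last one passes and at most one other does is at most $2\xi$. So the expected number of lost edges is $O(\xi N)$.

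Markov's inequality for the averages over $r$ of the two error terms, and Chebyshev's inequality for the sampling of buckets, complete the proof in random order.

\paragraph{Iid samples.}
Define all parameters with the stream length $m'=\lceil2m\ln(1/\xi)\rceil$ in place of $m$. The segments are already independent, so we condition only on the stream before them. We have $x_e\le T/m\le\xi^2$. An edge misses the main positions with probability at most $\xi$, and it occupies $O(\log(1/\xi))$ of them in expectation. So $O(\xi\log(1/\xi)N)$ edges are lost in expectation. The rest is unchanged.\qed

\subsection{Proof of Theorem~\ref{thm:upper}}

Write $\nu=\MM(G)$ and take $\xi=\Theta(\eps^4)$. We first treat random order. In parallel with everything else, we run greedy until it has $\nu_0=\poly(1/\eps)$ edges. If it never does, its size is a $2$-approximation and we output it. So we may assume $\nu\ge\nu_0$.

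For each guess $m'=\lfloor(1+\eps)^i\rfloor$ we run an instance on the positions $(\eps m',m']$. Only $O(\eps^{-1}\log(1/\eps))$ instances are active at a time. We output the result of the last instance that finishes, for which $m'=(1-O(\eps))m$.

The instance splits $(\eps m',2\eps m']$ into a large constant number of equal pieces, applies Theorem~\ref{thm:rough}(b) to each, and takes the median. With probability $0.99$, every piece contains $\Omega(\eps\nu)$ edges of a fixed maximum matching. Given the edge sets of the pieces, the runs are independent. So with probability $0.98$ the median lies between $\Omega(\eps\nu)$ and $O(\nu)$. From it we choose a power of two $N$ with $\nu/\eps\le N=O(\nu/\eps^2)$, and a pairwise independent hash function to $N$ buckets.

Let $G'$ be the graph at positions $(2\eps m',m']$. Given its edge set and the earlier stream, it arrives in random order. An edge of the fixed maximum matching is absent from $G'$ with probability $O(\eps)$. It has an endpoint that shares a bucket with another matched vertex with probability at most $4\nu/N\le4\eps$. Hence $\MM(\bar G')\ge(1-O(\eps))\nu$ with probability $0.98$. Lemma~\ref{lem:additive}, applied to $G'$, gives
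\[
(\tfrac12-O(\eps))\nu\le Z\le(1+O(\eps))\nu .
\]
Rescaling $Z$ and $\eps$ proves the claim.

For iid samples, choose $N$ from the median of a constant number of runs of Theorem~\ref{thm:rough}(a), and then apply the second part of Lemma~\ref{lem:additive}. The samples contain all but $\eps\nu$ edges of a maximum matching with probability $0.99$, so greedy again handles small $\nu$.\qed

\section{Lower Bound on the Space}\label{sec:lower}

We define two distributions on graphs, YES and NO, whose matching sizes differ by a factor close to $2$. They differ only in the law of an \emph{intensity} $\lambda_v$ attached to each vertex. We show that changing the law of a single $\lambda_v$ changes the acceptance probability of an algorithm by $O(n^{-5})$.

\subsection{The Hard Distributions}

Let $H=\Theta(1/\eps)$ be a large odd integer. Consider the simple random walk that starts at $1$ and is absorbed at $0$ and $H$. It is absorbed at $H$ with probability $1/H$, and at $0$ with maximum $h$ with probability $\frac1{h(h+1)}$. Choose $\ell$ so that it is absorbed within $\ell$ steps except with probability $H^{-4}$. Set
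\begin{gather*}
T=H\ell,\qquad k=T+\ell,\qquad \zeta=1/(TH^3),\qquad\Lambda_0=2/\zeta^2,\qquad\delta=\tfrac13(300k)^{-k},\\
s=\lfloor n^\delta\rfloor,\qquad R_j=s^{(300k)^j},\qquad D=R_k\le n^{1/3},\qquad D_j=D/R_j\ \ (j<k),\qquad D_k=\Lambda_0 .
\end{gather*}
Let $d\ge5/\delta$ be a multiple of $4$. We show that $s/2$ bits do not suffice, which proves Theorem~\ref{thm:lower} with $\delta/2$ in place of $\delta$.

\begin{lemma}\label{lem:moments}
There are a constant $\Lambda$ and two laws on $[0,\Lambda]$, called YES and NO, with the same first $d$ moments, such that $\Prb_{\rm YES}[\lambda=\Lambda_0]$ and $\Prb_{\rm NO}[\lambda=0]$ are both at least $1-H^{-2}$.
\end{lemma}

\begin{proof}
By Lagrange interpolation, $f(0)=c_0f(1)+\sum_{l=1}^dc_lf(lR)$ for all polynomials $f$ of degree at most $d$. As $R\to\infty$, we have $c_0\to1$ and $c_l\to0$ for $l\ge1$. Take $R$ large, move the terms with negative coefficients to the left, normalize the two sides, and scale the nodes by $\Lambda_0$.
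\end{proof}

\paragraph{Vertices.} Every vertex $v$ independently receives an intensity $\lambda_v$ from the YES or NO law, and a uniformly random \emph{type}. The type consists of a side (left or right), a start time $t_v\in[T]$, and steps $\omega_v\in\{\pm1\}^k$. The walk $p_v$ has $p_v(t_v)=1$ and moves by $\omega_v(t)$ at each later time $t\le k$, until it is absorbed at $0$ or $H$. Let $X=\{v:p_v(k)\ne0\}$.

Two vertices $a,b$ on opposite sides are \emph{$j$-mirrored} if $t_a,t_b\le j$, $p_a(j)+p_b(j)=H$, and $\omega_a(t)=-\omega_b(t)$ for all $t>j$. Their positions then sum to $H$ at all later times, so one of them lies in $X$.

For $\ell<j\le T$ and $1\le h<H$, let $C(j,h)$ be the set of vertices whose walk reaches $0$ within $\ell$ steps of its start and has maximum $h$, first attained at time $j$. If $h>H/2$, and $v\in C(j,h)$ and $w\in C(j,H-h)$ are on opposite sides, then $vw$ is a \emph{$j$-special} pair with \emph{center} $v$.

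\paragraph{Edges.} Every pair $ab$ independently receives level $j\in[k]$ with probability $D_j/n$, and no level otherwise. It also receives a uniform $z_{ab}\in[0,1]$. The edges are:
\begin{itemize}
\item the $j$-mirrored pairs of level $j<k$ (\emph{decoys});
\item the pairs of level $k$ that join opposite sides and meet $X$;
\item the $j$-special pairs of level $j$ with $z_{ab}\le\lambda_v/D_j$, where $v$ is the center (\emph{special edges}).
\end{itemize}

\begin{lemma}\label{lem:gap}
With probability $1-o(1)$, $\MM(G)\le(1+O(1/H))n/H$ under NO and $\MM(G)\ge(2-O(1/H))n/H$ under YES. The implied constants are absolute.
\end{lemma}

\begin{proof}
With high probability $|X|=(1/H+O(H^{-4}))n$. The set $X\cup\{v:\lambda_v>0\}$ is a vertex cover, which gives the first claim.

For the second, condition on the types and intensities. Consider two sets of at least $\zeta n$ vertices such that each pair between them is an edge with probability at least $\Lambda_0/n$. Except with probability $4^ne^{-2n}$, every two such sets are joined by an edge. A maximal matching between two such sets then misses fewer than $\zeta n$ vertices of the smaller one.

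Apply this to the vertices of $C(j,h)$ on one side with $\lambda_v=\Lambda_0$ and the vertices of $C(j,H-h)$ on the other side, for all $j$, all $h>H/2$ and both sides. These are at most $TH$ disjoint pairs of sets. Because the start time is uniform, both sets have size at least
\[
(1-H^{-2})\Bigl(\frac1{h(h+1)}-H^{-4}\Bigr)\frac n{2T}-o(n).
\]
There are $(1-1/H)T$ values of $j$, and $\sum_{H/2<h<H}\frac1{h(h+1)}=\frac2{H+1}-\frac1H$. So we obtain a matching of $(1/H-O(H^{-2}))n$ special edges, which avoids $X$. At least $n/4$ vertices on each side are outside $X$ and in no set $C(j,h)$ vertex matched so far. In the same way, edges of level $k$ match all but $2\zeta n$ vertices of $X$ to them.
\end{proof}

From now on, implied constants may depend on $\eps$ and $c$, and $n$ is large.

\subsection{A Small Memory Forgets Most Unverified Edges}

Our main tool concerns the following abstract process. Let $\log^2n\le s$, $s^2\le u\le n$ and $\beta=u^{-30k}$. Let $\Gamma=\mathbb F_2^{k'}$ with $1\le k'\le k$, let $|V|\le n$, and let $\sigma\in\Gamma^V$ be a hidden labeling. Add a vertex $o$ with $\sigma_o=0$.

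\begin{definition}
An \emph{experiment} updates a state of $s$ bits, with a fixed initial value, in at most $u$ rounds. The rounds are independent given $\sigma$ and are of two kinds.

In a \emph{graph round}, a graph $G$ on $V\cup\{o\}$, with arbitrary side information, is drawn independently of $\sigma$. The new state is a function of the old state, $G$, and the values $\sigma_a+\sigma_b$ on the edges $ab$ of $G$. We require:
\begin{itemize}
\item[(G1)] For $Y\subseteq V$ with $|Y|\le u^2$, the probability that at least $i$ vertices of $Y$ are connected in $G$ to another vertex of $Y\cup\{o\}$ is at most $\beta^i$.
\item[(G2)] For $S\subseteq V$, the probability that no vertex of $S$ is isolated in $G$ is at most $2^{-|S|}$.
\end{itemize}
The $i$-th \emph{probe} has a set $W_i\subseteq V$ with $|W_i|\ge\beta^{-3}$ and a value $\tau_i\in\Gamma$. A vertex $w$ is drawn uniformly from $\{w\in W_i:\sigma_w=\tau_i\}$. The new state is a function of the old state and $w$.
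\end{definition}

The update functions do not depend on $\tau$. Let $\mu^\tau_\sigma$ be the law of the final state.

\begin{lemma}[Forgetting lemma]\label{lem:forget}
Fix an experiment, a vector $\tau$, and a nonempty set $I$ of probes. For $i\in I$ let $\tau^i$ differ from $\tau$ only in coordinate $i$. Then for all but a $2^{-6s}$ fraction of labelings $\sigma$,
\[
\frac1{|I|}\sum_{i\in I}\bigl\|\mu_\sigma^{\tau^i}-\mu_\sigma^\tau\bigr\|_1\le\frac{40s}{|I|}+\frac4{u^2}.
\]
\end{lemma}

The bound holds for a fixed $\sigma$, so it applies to an observer who later learns all of $\sigma$. The proof is given in Appendix~\ref{app:forget}.

\subsection{One Special Edge}\label{sec:one}

We treat both models by letting pairs \emph{arrive} in the time interval $[0,1]$. In random order, each pair arrives once, at an independent uniform time, and we set $c=1$. In the iid model, we replace $c$ by an integer at least twice as large and let each pair arrive according to a Poisson process of rate $c$. The stream lists the arrivals of edges. In the iid model it contains enough samples with probability $1-o(1)$.

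Fix an algorithm with $s/2$ bits. By averaging we may fix its random bits, and we extend its transition function arbitrarily to invalid streams. We add $O(\log n)$ bits to its state, for a counter and for the value of $m$ that it is told.

Fix a vertex $v$, the intensities of all other vertices, and a type for $v$ that lies in $C(j,h)$ with $h>H/2$. Let $u=R_j^3$, so that $D\ge R_{j+1}=u^{100k}$. Divide $[0,1]$ into $400kcD$ equal \emph{slots}. Group them into \emph{windows} of $R_j^2$ consecutive slots, and let $\theta$ be the length of a window.

\paragraph{The setup.} The \emph{public part} of a type is its side, its start time and its first $j$ steps. The remaining steps of $w\ne v$ form its hidden label $\sigma_w\in\Gamma=\mathbb F_2^{k-j}$. We condition on the following \emph{setup}, which leaves $\sigma$ uniform. It includes all public parts, and in addition:
\begin{itemize}
\item In random order, the slot of each pair avoiding $v$ and the window of each pair containing $v$. The \emph{groups} of a window are obtained by partitioning the vertices $w$ for which $vw$ arrives in it, according to their public parts.
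\item In the iid model, the levels of all pairs and the variables $z_{ab}$ of the pairs avoiding $v$. The \emph{groups} of each window are obtained by partitioning the vertices $w$ for which $vw$ has level at most $j$, according to this level and their public parts.
\end{itemize}
Given the setup, $\sigma$ and the set of special edges at $v$, the windows are independent.

A pair is \emph{active} in a slot if it has a level and arrives in that slot. It is \emph{heavy} if its level exceeds $j$, or if it has level $j'\le j$ and $z_{ab}\le\Lambda/D_{j'}$. A pair has a level with probability at most $kD/n$, and is heavy with probability $O(D/(nR_{j+1}))$. By Chernoff bounds, the setup is \emph{typical} with probability $1-e^{-\Omega(s)}$, meaning the following.
\begin{itemize}
\item[(i)] In each slot, each pair avoiding $v$ is active with probability at most $1/D$. The expected number of such active pairs at any vertex is at most $1/100$, and that of heavy ones is at most $s/R_{j+1}$.
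\item[(ii)] Each group has size within a factor $2$ of its expectation. This expectation is $\Theta(\theta n)$ in random order and $\Theta(D_{j'})$ for level $j'$ in the iid model. In particular each group has at least $\beta^{-3}$ vertices.
\item[(iii)] A given window contains an arrival of a pair at $v$ of level above $j$ with probability at most $1/u$.
\end{itemize}
The events in (i) are independent over pairs and slots. Call $\sigma$ \emph{balanced} if every label has frequency $(1\pm\beta)/|\Gamma|$ in every group. All but a $2^{-2s}$ fraction of labelings are balanced.

For a window $r$, let $W_r^*$ be the set of vertices $w$ in its groups for which $vw$ is special and, in the iid model, has level $j$.

\begin{lemma}\label{lem:one}
For a typical setup, all but a $2^{-s}$ fraction of labelings $\sigma$ are balanced and satisfy the following for every window $r$ and every state at its start. Let $\mu$ be the law of the state at the end of the window when no special edge at $v$ arrives. Let $\mu_w$ be the law when $vw$ is added once, at a uniform time in the window. Then $\E_{w\in W_r^*}\|\mu_w-\mu\|_1\le s^{-3}$.
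\end{lemma}

\begin{proof}
We write the window as an experiment on $V=[n]\setminus\{v\}$.

\paragraph{Slots are graph rounds.}
For each active pair $ab$ avoiding $v$, put the edges $ao$ and $bo$ into $G$ if the pair is heavy, and the edge $ab$ otherwise. A pair that is not heavy can only be a decoy of level at most $j$. Whether it is one depends only on its level, the public parts and $\sigma_a+\sigma_b$. So the round has enough information to run the algorithm through the slot, once it knows the edges at $v$.

For (G1), call a path of active pairs a \emph{witness} if it starts in $Y$ and ends either at another vertex of $Y$ or with a heavy pair. By (i), the expected number of witnesses is at most
\[
2|Y|^2/D+2|Y|s/R_{j+1}\le\beta^3 .
\]
A connected graph with $t\ge2$ terminals contains $\lfloor t/2\rfloor\ge t/3$ edge-disjoint paths between distinct terminals. So the event in (G1) yields at least $i/3$ edge-disjoint witnesses. By independence and a union bound, it has probability at most $\beta^i$.

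The event in (G2) requires $t=\lceil|S|/2\rceil$ active pairs meeting $S$. Its probability is at most $(|S|/100)^t/t!\le2^{-|S|}$.

\paragraph{Edges at $v$ are probes.}
Consider a \emph{list} of entries (slot, group, label). Each entry is a probe, which draws a vertex $w$ with that label from that group and produces an arrival of $vw$ in that slot. For balanced $\sigma$, the non-special edges at $v$ in the window can be generated, up to total variation $O(1/u)$, from a list that is a Poisson process. Its law does not depend on $\sigma$, its slots are uniform, and its mean size is at most $R_j^2/50$. Indeed, (iii) removes the levels above $j$. In random order, replacing the Bernoulli variables by Poisson variables costs $O(R_j^2D/n)$. Replacing the label frequencies by $1/|\Gamma|$ costs $O(R_j^2\beta)$.

Except with probability $O(1/u)$, a list has at most $u/2$ entries and at most $\log n$ in each slot. The same is true after adding $s^8+1$ entries with uniform slots. For such a list we run the probes of a slot just before its graph round and keep their results in the state. This is an experiment with $s$ bits and at most $u$ rounds.

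\paragraph{Adding a special probe.}
The set $W_r^*$ is a disjoint union of sets $\{w\in W:\sigma_w=\tau^*\}$ with $W$ a group, so it suffices to treat one of them. Let $\tau^\circ$ be the label opposite to the hidden steps of $v$. The vertices of $W$ have position $H-h$ at time $j$, so those with label $\tau^\circ$ are $j$-mirrored with $v$. Hence the number of entries with group $W$ and label $\tau^\circ$ is Poisson with mean $\Omega(\theta D_j)=\Omega(R_j)$.

Let $\mu^l$ be the final law when $l$ entries with group $W$, label $\tau^*$ and uniform slots are added to the list. Define $\mu_w^l$ in the same way, with the extra arrival of $vw$. Let $L=s^8$ and $l\le L$. We pass from $l$ to $l+1$ in two steps.
\begin{enumerate}
\item Add one entry with group $W$, label $\tau^\circ$ and a uniform slot. This shifts a Poisson variable by one, and costs $O(R_j^{-1/2})$.
\item Change the label of a uniformly random such entry to $\tau^*$. By Lemma~\ref{lem:forget}, this costs $O(s/R_j+1/u)$.
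\end{enumerate}
The same steps apply to $\mu_w^l$, once we fix the slot of $vw$ and build this arrival into its graph round.

In step 2 the exceptional labelings depend on the list. Since the law of the list does not depend on $\sigma$, Markov's inequality shows that all but a $u2^{-6s}$ fraction of labelings are exceptional for lists of total probability at most $1/u$. We take a union bound over the $2^s\poly(n)$ choices of state, window, $W$, $\tau^*$, $l$, $w$ and slot. As $R_j\ge s^{300}$, the remaining labelings satisfy
\[
\|\mu^{L+1}-\mu\|_1\le s^{-4},\qquad\|\mu_w^L-\mu_w\|_1\le s^{-4}\quad\text{for all }w .
\]

\paragraph{Forgetting its name.}
Given $\sigma$, the $L+1$ added probes draw independent vertices and play symmetric roles. So the final state has at most $s/(L+1)$ bits of information about the first of them. By Pinsker's inequality, $\E_w\|\mu_w^L-\mu^{L+1}\|_1\le\sqrt{2s/L}$. The triangle inequality completes the proof.
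\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

Let acceptance be any event determined by the final state.

\paragraph{Changing one intensity.}
The intensity of $v$ matters only if $v$ has a type as in Section~\ref{sec:one}. Fix a typical setup and a labeling that satisfies Lemma~\ref{lem:one}. The other cases have probability $e^{-\Omega(s)}$. The initial state may depend on the setup and on $\sigma$.

Let $W^*=\bigcup_rW_r^*$. Each $w\in W^*$ independently gives a special edge with probability $\pi\lambda_v$, where $\pi=1/n$ in random order and $\pi=1/D_j$ in the iid model. In both cases $\pi|W^*|\le2$. Let $F(I)$ be the acceptance probability when the special neighbors of $v$ form the set $I$. As a function of $\lambda=\lambda_v$, the acceptance probability is
\[
\sum_{I\subseteq W^*}(\pi\lambda)^{|I|}\partial_I=\sum_ia_i\lambda^i,
\qquad\text{where }\partial_I=\sum_{I'\subseteq I}(-1)^{|I\setminus I'|}F(I').
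\]
Draw $w_1,\dots,w_i$ independently and uniformly from $W^*$. Treat the $vw_l$ as separate edges even if some names coincide, and let $\partial$ be the corresponding alternating sum. Then $|\partial|\le2^i$ and $|a_i|\le(2^i/i!)\,\E|\partial|$. We claim that
\begin{equation}\label{eq:partial}
\E|\partial|\le3\cdot2^is^{-d}\qquad\text{for }d<i\le\log n .
\end{equation}

Except with probability $e^{-\Omega(s)}$, the $i$ edges have at most $s$ arrivals in total. Given their number, the arrivals fall into windows independently, and each hits a given window with probability $O(\theta)\le s^{-6}$. So the probability that $d/4$ arrivals fall into a window used by a previous one is at most $(s^2\cdot s^{-6})^{d/4}=s^{-d}$. Otherwise we can choose $d/2$ indices $l$ such that every arrival of $vw_l$ is alone in its window. Condition on the windows of all arrivals. The names $w_l$ remain independent. If $vw_l$ arrives in window $r$, then $w_l$ is uniform in $W_r^*$.

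For each chosen $l$, write the difference between the presence and absence of $vw_l$ as a telescoping sum of at most $s$ terms. Each term toggles one arrival, with the earlier arrivals of $vw_l$ \emph{absent} and the later ones present. Expand the differences for all other indices. This writes $\partial$ as a sum of at most $2^is^{d/2}$ terms. In each term, a signed measure on states is propagated through the windows.

A window without a toggle does not increase the $\ell_1$ norm of this measure. At the toggle of $vw_l$, the measure does not yet depend on $w_l$, so Lemma~\ref{lem:one} multiplies its expected norm by at most $s^{-3}$. Each term therefore has expected absolute value at most $s^{-3d/2}$. This proves~\eqref{eq:partial}.

The two laws of $\lambda_v$ have the same first $d$ moments. Switching between them changes the acceptance probability by at most
\[
\sum_{i>d}|a_i|\Lambda^i\le3s^{-d}e^{4\Lambda}+\sum_{i>\log n}\frac{(4\Lambda)^i}{i!}=O(n^{-5}).
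\]
Switching the vertices one at a time, we find that the acceptance probabilities under YES and NO differ by $O(n^{-4})$.

\paragraph{Telling the algorithm $m$.}
Choose a threshold that separates the outputs of a $(2-\eps)$-approximation in the two cases of Lemma~\ref{lem:gap}.

In random order, for each $m'\le n^2$ run the algorithm with the value $m'$. Accept if the counter shows $m'$ edges and the output exceeds the threshold. Summing over $m'$ shows that, when the algorithm is told the true $m$, the probabilities of exceeding the threshold under YES and NO differ by $O(n^{-2})$.

In the iid model write $m=m_0+m_*$, where $m_*$ counts the special edges. We tell the algorithm $m'=m_0+\lfloor\E m_*\rfloor$. The mean $\E m_*$ is the same under YES and NO, and $m_0$ is determined by the setup and $\sigma$. So the bound $O(n^{-4})$ applies, and it remains to compare $m'$ with $m$.

The indicators summed in $m_*$ have probability $O(1/n)$. They are independent on disjoint pairs and have covariance $O(n^{-2})$ on overlapping ones. Thus $\E|m-m'|=O(\sqrt n)$. Now condition on the types, the special edges and the stream. Up to a constant, $m_0$ is the number of non-special edges that never arrived, which is a sum of independent indicators. With high probability its variance is $\Omega(nD_T)$, because $\Omega(n^2)$ pairs are $T$-mirrored and each that was not seen is an edge with probability $\Theta(D_T/n)$. Shifting such a sum by $t$ changes its law by $O(|t|/\sqrt{nD_T})$ in total variation. Since $D_T\to\infty$, replacing $m$ by $m'$ changes the joint law with the stream by $o(1)$.

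In both models the algorithm distinguishes YES from NO with advantage $o(1)$. By Lemma~\ref{lem:gap}, a $(2-\eps)$-approximation that succeeds with probability $2/3$ has advantage $1/3-o(1)$. This is a contradiction.\qed

\begin{thebibliography}{KMNT20}
\small
\bibitem[AJX26]{AJX26} S. Assadi, M. Jiang, M. Xiang. Semi-streaming matching in a single pass II: Greedy is optimal. arXiv:2607.14656, 2026.
\bibitem[AKL17]{AKL17} S. Assadi, S. Khanna, Y. Li. On estimating maximum matching size in graph streams. SODA 2017.
\bibitem[AS23]{AS23} S. Assadi, J. Sundaresan. (Noisy) gap cycle counting strikes back: Random order streaming lower bounds for connected components and beyond. STOC 2023.
\bibitem[AV21]{AV21} S. Assadi, Vishvajeet N. Graph streaming lower bounds for parameter estimation and property testing via a streaming XOR lemma. STOC 2021.
\bibitem[Beh21]{Beh21} S. Behnezhad. Time-optimal sublinear algorithms for matching and vertex cover. FOCS 2021.
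\bibitem[BRR23]{BRR23} S. Behnezhad, M. Roghani, A. Rubinstein. Sublinear time algorithms and complexity of approximate maximum matching. STOC 2023.
\bibitem[CCE+16]{CCE16} R. Chitnis, G. Cormode, H. Esfandiari, M. Hajiaghayi, A. McGregor, M. Monemizadeh, S. Vorotnikova. Kernelization via sampling with applications to finding matchings and related problems in dynamic graph streams. SODA 2016.
\bibitem[Edm65]{Edm65} J. Edmonds. Maximum matching and a polyhedron with 0,1-vertices. J. Res. Nat. Bur. Standards 69B, 1965.
\bibitem[EHL+15]{EHL15} H. Esfandiari, M. Hajiaghayi, V. Liaghat, M. Monemizadeh, K. Onak. Streaming algorithms for estimating the matching size in planar graphs and beyond. SODA 2015.
\bibitem[FHM26]{FHM26} A. Farhadi, M. Hajiaghayi, M. Monemizadeh. Constant-factor matching-size estimation in random-order streams. arXiv:2611.21294, 2026.
\bibitem[FMW25]{FMW25} Y. Fei, D. Minzer, S. Wang. Multi-pass streaming lower bounds for approximating Max-Cut. FOCS 2025.
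\bibitem[GKK+07]{GKK07} D. Gavinsky, J. Kempe, I. Kerenidis, R. Raz, R. de Wolf. Exponential separations for one-way quantum communication complexity, with applications to cryptography. STOC 2007.
\bibitem[GPW17]{GPW17} M. G\"o\"os, T. Pitassi, T. Watson. Query-to-communication lifting for BPP. FOCS 2017.
\bibitem[KKS14]{KKS14} M. Kapralov, S. Khanna, M. Sudan. Approximating matching size from random streams. SODA 2014.
\bibitem[KKS15]{KKS15} M. Kapralov, S. Khanna, M. Sudan. Streaming lower bounds for approximating MAX-CUT. SODA 2015.
\bibitem[KMNT20]{KMNT20} M. Kapralov, S. Mitrovi\'c, A. Norouzi-Fard, J. Tardos. Space efficient approximation to maximum matching size from uniform edge samples. SODA 2020. arXiv:1907.05725.
\bibitem[MMPS17]{MMPS17} M. Monemizadeh, S. Muthukrishnan, P. Peng, C. Sohler. Testable bounded degree graph properties are random order streamable. ICALP 2017.
\bibitem[NO08]{NO08} H. N. Nguyen, K. Onak. Constant-time approximation algorithms via local improvements. FOCS 2008.
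\bibitem[O'D14]{OD14} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem[RRSS09]{RRSS09} S. Raskhodnikova, D. Ron, A. Shpilka, A. Smith. Strong lower bounds for approximating distribution support size and the distinct elements problem. SIAM J. Comput. 39(3), 2009.
\bibitem[YYI09]{YYI09} Y. Yoshida, M. Yamamoto, H. Ito. An improved constant-time approximation algorithm for maximum matchings. STOC 2009.
\end{thebibliography}

\appendix
\section{Proof of Lemma~\ref{lem:forget}}\label{app:forget}

Put $K=10s$ and $q=s^2$. We show that after every round the state behaves as if it depended on $\sigma$ and $\tau$ only through at most $K$ linear equations.

\paragraph{Systems of equations.}
Add a vertex $o_i$ with $\sigma_{o_i}=\tau_i$ for each probe, and call $o,o_1,o_2,\dots$ \emph{anchors}. A \emph{system} is a graph on $V$ and the anchors whose edges carry values in $\Gamma$, such that the values sum to zero on every cycle and no two anchors are connected. An edge $ab$ with value $y$ stands for the equation $\sigma_a+\sigma_b=y$. A system $\kappa$ is solvable for every $\tau$. Let $\phi_\kappa^\tau(\sigma)$ be the indicator of its solution set, scaled to have mean $1$.

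A system \emph{implies} an equation if it has a path between the two endpoints whose values sum to the value of the equation. A \emph{forest} is an acyclic system. If a forest $\kappa$ has $|\kappa|$ edges, then its set $V(\kappa)$ of non-anchor endpoints satisfies $|\kappa|\le|V(\kappa)|\le2|\kappa|$. A set $S\subseteq V$ is \emph{closed} in a graph if each of its vertices is connected to an anchor or to another vertex of $S$.

\paragraph{The invariant.}
After $t$ rounds we construct weights $a_t(M,\kappa)\ge0$ that do not depend on $\tau$ and have total at most $1$. Here $M$ is a state and $\kappa$ is a forest with at most $K$ edges that uses no anchor of a later probe. The weights satisfy:
\begin{itemize}
\item[(I1)] For each $\tau$ and all but a $t2^{-8s}$ fraction of $\sigma$, the vector $F_t^\tau(M)=\sum_\kappa a_t(M,\kappa)\phi^\tau_\kappa(\sigma)$ is within $tu^{-3}$ in $\ell_1$ of the law of the state.
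\item[(I2)] For $|S|\le12q$, the pairs $(M,\kappa)$ with $S$ closed in $\kappa$ have total weight at most $(t\beta)^{|S|}$.
\end{itemize}
For $t=0$, put weight $1$ on the initial state and the empty forest.

The invariant implies the lemma. Apply (I1) after the last round to $\tau$ and to all $\tau^i$, which excludes at most a $2^{-6s}$ fraction of labelings. Let $b_i^\tau$ be the mass contributed to $F^\tau$ by the forests that use $o_i$. All other forests contribute equally to $F^\tau$ and $F^{\tau^i}$. Both vectors have total mass $1\pm u^{-2}$, so $b_i^{\tau^i}\le b_i^\tau+2u^{-2}$. Hence
\[
\|\mu_\sigma^{\tau^i}-\mu_\sigma^\tau\|_1\le b_i^\tau+b_i^{\tau^i}+2u^{-2}\le2b_i^\tau+4u^{-2}.
\]
A forest uses at most $K$ anchors, so $\sum_ib_i^\tau\le2K$. This gives the stated bound. It remains to pass from $t$ to $t+1$.

\paragraph{Step 1: applying the round.}
If the round is the $i$-th probe, let $G$ be the single edge $wo_i$ with $w$ uniform in $W_i$. It satisfies (G1) and (G2) with $o_i$ in the role of $o$. For either kind of round, a \emph{case} is a triple $c=(M,\kappa,G)$, with weight $a(c)=a_t(M,\kappa)\Prb[G]$. Discard the cases in which $G$ connects a vertex of $V(\kappa)$ to another vertex of $V(\kappa)\cup\{o\}$.

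In a graph round, split the weight of each remaining case evenly among \emph{atoms}, one for each assignment $y$ of values to $G$ that sums to zero on cycles. In a probe, each case has one atom, with value $y=0$. An atom $\omega$ determines the next state $M(\omega)$ and the system $\kappa\cup(G,y)$. Because of the discarding, the equations of $G$ are independent of those of $\kappa$, so $\phi_\omega^\tau=\phi_\kappa^\tau\phi_{(G,y)}^\tau$. The weights $a(\omega)$ do not depend on $\tau$. Define
\[
F'(M')=\sum_{\omega:\,M(\omega)=M'}a(\omega)\phi_\omega^\tau(\sigma).
\]
In a graph round, $\phi_{(G,y)}(\sigma)$ divided by the number of assignments is the indicator that $\sigma$ produces $y$. In a probe, $\phi^\tau_{(G,0)}(\sigma)/|W_i|$ is within a factor $1\pm2\beta$ of the probability of drawing $w$, for all but a $2^{-10s}$ fraction of $\sigma$. For each $\kappa$, the discarded graphs have probability $O(\beta)$ given $\sigma$, by (G1) or by the size of $W_i$. When (I1) holds, $F_t^\tau$ has mass at most $2$. So $F'$ is within $O(\beta)$ of the result of applying the round to $F_t^\tau$.

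We next show that
\begin{equation}\label{eq:closed}
a\{\omega:S\text{ is closed in }\omega\}\le
\begin{cases}((t+1)\beta)^{|S|}&\text{if }|S|\le12q,\\ 2^{-9q}&\text{if }|S|>10q.\end{cases}
\end{equation}
Let $S_1$ be the largest subset of $S$ that is closed in $\kappa$. The vertices of $S\setminus S_1$ lie in distinct anchor-free components of $\kappa$. Put $Y=S\cup V(\kappa)$. If $S$ is closed in $\kappa\cup G$, each of these components contains a vertex that $G$ connects to another vertex of $Y\cup\{o\}$. By (G1) and (I2), the weight is at most
\[
\sum_{S_1\subseteq S}(t\beta)^{|S_1|}\beta^{|S\setminus S_1|}=((t+1)\beta)^{|S|}.
\]
For the second bound, no vertex of $S\setminus V(\kappa)$ is isolated in $G$. Apply (G2) and $|V(\kappa)|\le2K\le q$.

\paragraph{Step 2: cutting into pieces.}
Let $\gamma=2u\beta$. For each state $M'$, start with the set $\cR$ of atoms with $M(\omega)=M'$, and repeat the following while $a(\cR)\ge2^{-K}$. Among the forests $\kappa'$ with at most $6q$ edges that satisfy
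\[
a\{\omega\in\cR:\omega\text{ implies }\kappa'\}\ge\gamma^{|\kappa'|}a(\cR),
\]
choose one with the most edges. The empty forest always qualifies. The atoms of $\cR$ that imply $\kappa'$ form a \emph{piece} $\cA$. Remove $\cA$ from $\cR$ and set $a_{t+1}(M',\kappa')=a(\cA)$.

The set $V(\kappa')$ is closed in every atom of $\cA$, so~\eqref{eq:closed} gives
\[
\gamma^{|\kappa'|}2^{-K}\le a(\cA)\le(\gamma/2)^{|\kappa'|}.
\]
Thus $|\kappa'|\le K$ and $a(\cA)\ge\beta^K\ge2^{-q/2}$. In particular there are at most $2^{q/2}$ pieces. A set closed in $\kappa'$ is closed in every atom of $\cA$, so~\eqref{eq:closed} also gives (I2) for $t+1$. Finally, by the maximality of $\kappa'$, every forest $\kappa''$ that extends $\kappa'$ by $i\le5q$ edges satisfies
\begin{equation}\label{eq:spread}
a\{\omega\in\cA:\omega\text{ implies }\kappa''\}\le\gamma^ia(\cA).
\end{equation}

\paragraph{Step 3: a piece depends on little beyond its forest.}
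Fix a piece $\cA$ and a vector $\tau$. Choose one vertex in each anchor-free component of $\kappa'$, counting isolated vertices, and let $V'$ be the set of chosen vertices. The solutions of $\kappa'$ are parametrized by the Boolean cube $\Gamma^{V'}$. Define functions $g$ and $g_c$ on this cube by
\[
\sum_{\omega\in\cA}a(\omega)\phi_\omega^\tau=a(\cA)\,\phi_{\kappa'}^\tau\,g,\qquad
\sum_{\omega\in\cA\cap c}a(\omega)\phi_\omega^\tau=a(\cA\cap c)\,\phi_{\kappa'}^\tau\,g_c ,
\]
for the cases $c$ that meet $\cA$. These functions are nonnegative and have mean $1$. Moreover $g=\sum_c\pi_cg_c$ with $\pi_c=a(\cA\cap c)/a(\cA)$. We show that $g$ is almost always close to $1$.

The atoms of one case satisfy $\sum_{\omega\in c}a(\omega)\phi^\tau_\omega\le a(c)|\Gamma|^{K+1}$. Therefore
\[
\sum_c\pi_c\|g_c\|_\infty\le|\Gamma|^{K+1}/a(\cA)\le2^q .
\]
We have $\|g_c\|_2^2\le\|g_c\|_\infty$ and $\|g_c\|_{1+\rho}^2\le\|g_c\|_\infty^{2\rho}$. So~\eqref{eq:hyper} with $\rho=1/q$ and Jensen's inequality give
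\begin{equation}\label{eq:level}
\sum_c\pi_c\sum_\chi\hat g_c(\chi)^2\le2^q,\qquad
\sum_c\pi_c\sum_\chi q^{-\deg\chi}\,\hat g_c(\chi)^2\le4 .
\end{equation}

Let $\chi$ be a nontrivial character, and let $S\subseteq V'$ be the set of vertices on which it depends, so that $\deg\chi\le k|S|$. The function $g_c$ is invariant under adding a constant to $\sigma$ on an anchor-free component of the graph $\kappa\cup G$ of $c$. Hence $\hat g_c(\chi)=0$ unless $S$ is closed in that graph. Let $\pi(S)$ be the total $\pi$-weight of the cases in which $S$ is closed. By Cauchy--Schwarz,
\begin{equation}\label{eq:cs}
\hat g(\chi)^2\le\pi(S)\sum_c\pi_c\,\hat g_c(\chi)^2 .
\end{equation}
Write $g=1+g_{\rm low}+g_{\rm high}$, according to whether $|S|\le10q$ or $|S|>10q$.

Suppose $|S|\le10q$. The vertices of $S$ lie in distinct anchor-free components of $\kappa'$. So an atom in which $S$ is closed implies a forest that extends $\kappa'$ by $\lceil|S|/2\rceil$ edges, each joining a vertex of $S$ to another vertex of $S$ or to an anchor. There are at most $|S|(|S|+u+1)|\Gamma|\le u^3/2$ choices for each edge and its value. By~\eqref{eq:spread},
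\[
\pi(S)\le(u^4\beta)^{\lceil|S|/2\rceil}\le u^{-13k|S|}.
\]
Since $2q^2\le u^3$, it follows that $(2q)^{\deg\chi}\pi(S)\le u^{-10}q^{-\deg\chi}$. Now~\eqref{eq:hyper}, \eqref{eq:cs} and~\eqref{eq:level} give $\|g_{\rm low}\|_{2q}\le2u^{-5}$. So $|g_{\rm low}|\le4u^{-5}$ except with probability $2^{-2q}$.

Suppose $|S|>10q$. By~\eqref{eq:closed}, $\pi(S)\le2^{-9q}/a(\cA)\le2^{-8q}$. Then~\eqref{eq:cs} and~\eqref{eq:level} give $\|g_{\rm high}\|_2^2\le2^{-7q}$. So $|g_{\rm high}|\le u^{-5}$ except with probability $2^{-2q}$.

\paragraph{Step 4: adding the errors.}
By a union bound over the pieces, all but a $2^{-q}$ fraction of labelings satisfy $|g-1|\le5u^{-5}$ for every piece whose forest they solve. The atoms that belong to no piece have total weight at most $2^s2^{-K}=2^{-9s}$. By Markov's inequality, they contribute at most $u^{-4}$ to $F'$ for all but a $u^42^{-9s}$ fraction of labelings. Outside these exceptional sets, $\|F_{t+1}^\tau-F'\|_1=O(u^{-4})$.

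Applying a round does not increase $\ell_1$ distances. Together with Step 1, the error therefore grows by $O(\beta+u^{-4})\le u^{-3}$, and the exceptional fraction grows by at most $2^{-8s}$. This proves (I1) for $t+1$.\qed

\end{document}
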